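\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\title{On non-Borel relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\LR}{L(\mathbb{R})}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\maketitle

\noindent{\bf Abstract.} We look for the minimal obstructions to being Borel, or smooth, among relations of arbitrary descriptive complexity. Assuming determinacy in $\LR$, we prove that an equivalence relation in $\LR$ on a Polish space either is Borel reducible to equality, or contains a continuous copy of one of nine concrete relations. These nine relations are pairwise incomparable for Borel reducibility. This extends the Harrington-Kechris-Louveau theorem to all projective relations and beyond, without weakening the notion of smoothness. We extend Silver's theorem in the same way, with three relations, and we give an antichain basis with 28 elements for the non-Borel locally countable relations. The main tool is a continuous copy of the space of trees, preserving well-foundedness and ill-foundedness, whose points generate models with pairwise trivial intersections.

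\medskip

\noindent{\it Mathematics Subject Classification.} Primary: 03E15, Secondary: 03E60, 03E45, 54H05

\noindent{\it Keywords and phrases.} antichain basis, continuous reducibility, determinacy, equivalence relation, locally countable, smooth, tagged tree

\section{Introduction}

Let $R,S$ be binary relations on Polish spaces $X,Y$. A map $f:X\to Y$ is a {\bf reduction} of $R$ to $S$ if $R=(f\times f)^{-1}(S)$. We write $R\leq_BS$, $R\leq_cS$ or $R\sqsubseteq_cS$ when some reduction is respectively Borel, continuous, or injective and continuous. Given one of these quasi-orders and a class of relations, a {\bf basis} is a subclass having an element below each member of the class. It is an {\bf antichain basis} if its elements are pairwise incomparable.

In [L1] and [L2], Lecomte asks when a Borel relation belongs to a given class ${\bf\Sigma}^0_\xi$ or ${\bf\Pi}^0_\xi$, and gives an answer by finite antichain bases in a number of cases. For instance, if $\xi\geq3$, then 34 relations suffice in the locally countable case (Theorem 1.2 in [L2]). We are interested in the question that comes before this one: when is a relation Borel at all? For equivalence relations, we ask when a relation is {\bf smooth}, i.e., Borel reducible to equality on $2^\omega$, and when it has countably many classes.

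For Borel equivalence relations, the last two questions are settled by the two basic dichotomies of the subject. By Silver's theorem [Si], a co-analytic equivalence relation $E$ has uncountably many classes exactly when $(2^\omega,=)\sqsubseteq_cE$. By the Harrington-Kechris-Louveau theorem [Ha-K-Lo], a Borel equivalence relation $E$ is non-smooth exactly when $\E_0\sqsubseteq_cE$, where $\E_0$ is eventual agreement on $2^\omega$. Both statements fail for analytic relations. The classical extensions keep the single obstruction and weaken the other alternative. They allow a well-orderable quotient (Burgess [Bu], Harrington and Sami [Ha-S], Woodin), or sets of ordinals as complete invariants (Hjorth and Kechris [Hj-K], Hjorth [Hj]). Here we leave the other alternative unchanged, and we find all the missing obstructions. There are finitely many of them, however complex the relation is.

\medskip

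{\it Throughout the paper, we work in ZFC and assume that the axiom of determinacy holds in $\LR$.} This follows from large cardinals (see [Kan]). All projective relations are in $\LR$.

\head{Notation.} Let $\K:=2^\Q$ be the Cantor space of sets of rational numbers, $\W$ be the set of those which are well-ordered, $\I:=\K\setminus\W$, and $\D:=2\times\K$. We call $\W$ and $\I$ the two {\bf sides}. Both are dense, and $\W$ is co-analytic and not Borel. If $x\in\K$, then $|x|$ is the order type of the largest well-ordered initial segment of $x$.

\head{Examples.} Each side carries three obvious equivalence relations: the relation with one class (type $c$), the relation $|x|=|y|$ (type $l$), and equality (type $i$). We denote by $\E_{uv}$ the union of the relation of type $u$ on $\W$ and the relation of type $v$ on $\I$. Thus $\E_{lc}$ is the relation usually called $E_{\omega_1}$. Following [L1], we associate with a side $C$ the equivalence relation on $\D$ given by
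$$(\varepsilon,x)\ \E_3^C\ (\eta,y)\Leftrightarrow x=y\wedge(\varepsilon=\eta\vee x\in C).$$
Finally, $\F$ is the relation $\omega_1^r=\omega_1^{r'}$ on $2^\omega$, where $\omega_1^r$ is the first ordinal not recursive in $r$. It is analytic, and has $\aleph_1$ classes, all of them Borel (see [Ch]). We set
$$\mathcal{B}:=\{\E_0,\ \F,\ \E_{cc},\ \E_{lc},\ \E_{ic},\ \E_{ci},\ \E_{li},\ \E_3^\W,\ \E_3^\I\}.$$
Our main result is the following.

\begin{thm}\label{nine} Let $E\in\LR$ be an equivalence relation on a Polish space. Exactly one of the following holds:

(a) the relation $E$ is smooth,

(b) there is $\E\in\mathcal{B}$ such that $\E\sqsubseteq_cE$.

\noindent Moreover, $\mathcal{B}$ is a $\leq_B$-antichain.\end{thm}

So there are exactly nine minimal non-smooth equivalence relations in $\LR$, up to bireducibility, for each of our three quasi-orders. A basis for a smaller class can be read off from the list. For example, $\{\E_0,\E_{ci},\E_{li},\E_3^\W\}$ is an antichain basis for the non-smooth co-analytic equivalence relations. Silver's theorem takes the following form.

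\begin{thm}\label{three} Let $E\in\LR$ be an equivalence relation on a Polish space. Exactly one of the following holds:

(a) the relation $E$ has countably many classes,

(b) there is $\E\in\{(2^\omega,=),\E_{lc},\F\}$ such that $\E\sqsubseteq_cE$.

\noindent Moreover, these three relations form a $\leq_B$-antichain.\end{thm}

A relation is {\bf locally countable} if its vertical and horizontal sections are all countable. The next result is the counterpart of Theorem 1.2 in [L2] for the class of all Borel sets.

\begin{thm}\label{loc} There is a concrete $\sqsubseteq_c$-antichain basis with 28 elements for the class of non-Borel locally countable relations in $\LR$ on a Polish space. Two of its elements form a basis for the graphs in this class, and $\{\E_3^\W,\E_3^\I\}$ is a basis for the equivalence relations in this class.\end{thm}

These results come from a canonization theorem for functions whose values are sets of ordinals (Theorem \ref{can}). Its core is the following statement, in which $\Tr$ is the compact space of trees on $\omega$.

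\begin{thm}\label{inter} Let $A\in\LR$ be a set of ordinals. Then there is $g:\K\to\Tr$ injective continuous such that $g(x)$ is well-founded exactly when $x\in\W$, and
$$L[A,g(x)]\cap L[A,g(y)]=L[A]\mbox{ if }x\neq y.$$\end{thm}

Without the requirement on well-foundedness, a perfect set of mutually Cohen reals would do, by Solovay's lemma on mutually generic extensions [So]. The closest earlier work that we know of is due to Zapletal ([Z], see also [La-Z] and [Ch]). From a measurable cardinal, he obtains a Borel map reducing $\E_{lc}$, off countably many of its classes, to any analytic equivalence relation with unbounded pinned cardinal. We borrow from this work the idea of stretching a model along a linear order and forcing over the result. The forcing that we use is Steel's forcing with tagged trees [St].

The new difficulty is to control the ill-founded side. A finite part of $x$ does not show where the well-ordered part of $x$ ends. As a result, the condition attached to $x$ can be extended freely only at rare moments, and these moments need not be the same for $x$ and $y$. We bridge the gap between them with limits along an ultrafilter. This is an abstract version of the use of limit points in the constructions of [Sp] and of Lemma 2.8 in [L2].

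\head{Remark.} Some hypothesis beyond ZFC is necessary. Let $Z$ be a non-Borel analytic set. Theorem \ref{nine}, applied to the relation whose classes are $Z$ and its complement, shows that $Z$ is complete analytic. By [Ha], the completeness of all such sets implies that every real has a sharp.

\head{Question.} By Theorem \ref{nine}, the eight non-Borel elements of $\mathcal{B}$ form a basis for the non-Borel equivalence relations in $\LR$ which are not above $\E_0$. Can this last restriction be removed?

\medskip

Section 2 contains the main construction. Theorem \ref{inter} is proved in Section 3, Theorems \ref{nine} and \ref{three} in Section 4, and Theorem \ref{loc} in Section 5. We refer to [K] for descriptive set theory, and to [Kan] for sharps and determinacy.

\section{A family of generic trees}

In this section, $z$ is a real such that $z^\sharp$ exists. The cardinals $\omega_1=\aleph_1,\aleph_2,\dots$ are always those of the universe.

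\subsection{Preliminary results}

\head{Tagged trees.} Let $\delta$ be an infinite limit ordinal, and $\infty$ be a symbol regarded as larger than all ordinals. A condition of $\St_\delta$ is a map $p$ from a finite nonempty tree on $\omega$ into $\delta\cup\{\infty\}$ such that $p(\emptyset)=\infty$ and, for each node $uk$ of this tree,
$$p(uk)<p(u)\ \mbox{ or }\ p(uk)=p(u)\in\{0,\infty\}.$$
The values of $p$ are its {\bf tags}, and $q\leq p$ means that $q$ extends $p$. The forcing $\T_\delta$ consists of the conditions in which only the root has tag $\infty$. A generic filter $G$ for either forcing defines a tree $b_G$, made of the nodes with a nonzero tag. This tree is not in the ground model. It is well-founded in the case of $\T_\delta$. It is ill-founded in the case of $\St_\delta$, since by density each node with tag $\infty$ has a successor with tag $\infty$.

\head{Indiscernibles.} Let $(\iota_\alpha)$ enumerate the Silver indiscernibles of $L[z]$. A {\bf term} is a Skolem term of $L[z]$, which may mention $z$ and the $\aleph_n$'s, $n\geq1$. A set is {\bf $z$-definable} if it is the value of a term without variables.

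Let $J:=\Q\cup\{\lambda,\kappa\}$, where $\lambda,\kappa$ are two new points and $\Q<\lambda<\kappa$. Consider the Ehrenfeucht-Mostowski model of $z^\sharp$ generated by $J$ followed by $\omega$ further indiscernibles, which stand for the $\aleph_n$'s. If $a\subseteq J$ is finite, then $M(a)$ is the elementary submodel generated by $a$ and these further indiscernibles. In particular, the elements of $a$ are ordinals of $M(a)$.

A {\bf realization} of $a$ is an increasing map $e$ from $a$ into the countable Silver indiscernibles. It extends to an elementary embedding $e:M(a)\to L[z]$. We will use the following standard consequences of indiscernibility and remarkability (see Section 9 in [Kan]).

\medskip

\noindent(I1) Let $e,e'$ be realizations of $a,a'$, and $u\in M(a)$, $u'\in M(a')$. The truth in $L[z]$ of a formula about $e(u),e'(u')$ depends only on the way in which the ranges of $e$ and $e'$ are interlaced. There are finitely many such {\bf patterns}.

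\smallskip

\noindent(I2) Let $\nu\in a$, and $d$ be the set of elements of $a$ below $\nu$. If $u\in M(a)$ belongs to $L_\nu[z]$, then $u\in M(d)$, and $u$ belongs to $L_{\nu'}[z]$ for each $\nu'\in J$ above $d$.

\smallskip

\noindent(I3) If $\delta$ is a countable Silver indiscernible, then each subset of $L_\delta[z]$ in $L[z]$ is the value of a term at $\delta$ and finitely many smaller indiscernibles.

\head{Notation.} The following definitions are made inside the models $M(a)$. If $\nu\in J\setminus\{\kappa\}$, then $\PP^\nu:=\St_\nu$, and $\pi_\nu:\T_\kappa\to\PP^\nu$ replaces all the tags $\geq\nu$ with $\infty$. We also set $\PP^\kappa:=\T_\kappa$, and $\pi_\kappa$ is the identity. All these maps preserve the order.

A $\PP^\nu$-name for a subset of $\nu$ is {\bf new} if it is forced to be outside the ground model. Let $\dot S$ be a name for a subset of $\omega_1$, in any forcing, and $p$ be a condition. The {\bf stem} $\sigma(p,\dot S)\in2^{\leq\omega_1}$ is the longest initial segment of the characteristic function of $\dot S$ decided by $p$. Stems grow when $p$ is strengthened. If the stem has length $\xi<\omega_1$, which is always the case for a new name, then $p$ has extensions deciding ``$\xi\in\dot S$'' in both ways. We write $\rho\perp\rho'$ if the sequences $\rho,\rho'$ differ at a point where both are defined.

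\begin{lem}\label{limit} Let $\nu\in J$. We can associate with each $\PP^\nu$-name $\dot S$ for a subset of $\nu$ a $\T_\kappa$-name $\dot S^\nu$ for a subset of $\nu$, definably in $\nu$ and $\kappa$, in such a way that the following holds. Let $p\in\T_\kappa$, $\dot S_1,\dots,\dot S_r$ be such $\PP^\nu$-names, and $F_i$ be a finite subset of the domain of $\sigma(p,\dot S_i^\nu)$, for each $i$. Then some $c\leq\pi_\nu(p)$ in $\PP^\nu$ forces that $\dot S_i$ agrees with $\sigma(p,\dot S_i^\nu)$ on $F_i$, for each $i$.\end{lem}

\noindent{\bf Proof.} If $\nu=\kappa$, then we take $\dot S^\nu:=\dot S$. Otherwise, let $B$ be the regular open algebra of $\St_\nu$ in the ground model. If $G\subseteq\T_\kappa$ is generic, then $\pi_\nu[G]$ is downward directed, so it is contained in an ultrafilter on $B$. Let $\dot U$ be the least name for such an ultrafilter, and $\dot S^\nu$ be the canonical name for the set of $\xi<\nu$ such that the Boolean value of ``$\xi\in\dot S$'' is in $\dot U$.

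The condition $p$ forces that $\dot U$ contains $\pi_\nu(p)$, as well as the finitely many Boolean values expressing the required agreements. So their meet is not zero.\eop

We call $\dot S^\nu$ the {\bf limit name} of $\dot S$.

\subsection{The construction}

A {\bf state} is a pair $(a,p)$, where $a$ is finite, $\{\lambda,\kappa\}\subseteq a\subseteq J$, and $p\in M(a)$ is a condition of $\T_\kappa$. We enumerate in type $\omega$ the pairs $(t,d)$, where $d\subseteq J$ is finite and $t$ is a term with $\mbox{Card}(d)+1$ variables. If $\nu\in a$, then $N_n(a,\nu)$ is the finite set of values $t(d,\nu)\in M(a)$, where $(t,d)$ is among the first $n$ pairs, $d\subseteq a$ and $d<\nu$.

The next lemma is the basic step. Its clause (3) separates a name from the limit names attached to the other states. Its clause (2) turns a separation of this kind, obtained earlier, into a separation of the names themselves.

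\begin{lem}\label{move} Let $n\in\omega$, $(a,p),(a_1,p_1),\dots,(a_m,p_m)$ be states, and $\nu\in a$. Call {\bf instance} a tuple $(j,\mu,\dot S,\dot T,e,e')$ such that $1\leq j\leq m$, $\mu\in a_j$, $\dot S\in N_n(a,\nu)$ is a new $\PP^\nu$-name, $\dot T\in N_n(a_j,\mu)$ is a new $\PP^\mu$-name, and $e,e'$ are realizations of $a,a_j$. Then we can find $c\leq\pi_\nu(p)$ in $\PP^\nu\cap M(a)$, and $p'_j\leq p_j$ in $\T_\kappa\cap M(a_j)$, such that

(1) $c$ belongs to each dense open subset of $\PP^\nu$ which is in $N_n(a,\nu)$,

\noindent and, for each instance,

(2) if $e\big(\sigma(p,\dot S^\nu)\big)\perp e'\big(\sigma(\pi_\mu(p_j),\dot T)\big)$, then $e\big(\sigma(c,\dot S)\big)\perp e'\big(\sigma(\pi_\mu(p_j),\dot T)\big)$,

(3) $e\big(\sigma(c,\dot S)\big)\perp e'\big(\sigma(p'_j,\dot T^\mu)\big)$.\end{lem}

\noindent{\bf Proof.} By (I1), it is enough to consider one pair $(e,e')$ for each pattern. This leaves a finite number $N$ of instances. The three conclusions are preserved when $c$ and the $p'_j$'s are strengthened, so we can ensure them one after the other.

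\medskip

We start with (2), and argue in $M(a)$. Let $\dot S_1,\dots,\dot S_r$ be the new names in $N_n(a,\nu)$, and $\tau_i:=\sigma(p,\dot S_i^\nu)$. Say that $c\in\PP^\nu$ is {\bf settled} if, for each $i$, either $\tau_i\subseteq\sigma(c,\dot S_i)$ or $\tau_i\perp\sigma(c,\dot S_i)$. In the second case, $d_i(c)$ is the first point where these sequences differ. The settled conditions are dense: it suffices to decide whether $\dot S_i$ differs from $\tau_i$, and if so, the first point where it does.

We choose settled conditions $c_0,\dots,c_N\leq\pi_\nu(p)$ inductively, in such a way that $d_i(c_k)\neq d_i(c_l)$ whenever $l<k$ and both are defined. In order to get $c_k$, we apply Lemma \ref{limit} with $F_i$ the set of those $d_i(c_l)$, $l<k$, which are defined, and we take a settled extension.

Consider now an instance satisfying the hypothesis of (2), with $\dot S=\dot S_i$. Let $\rho:=e'\big(\sigma(\pi_\mu(p_j),\dot T)\big)$, $\xi$ be the first point where $\rho$ and $e(\tau_i)$ differ, and $\rho_k:=e\big(\sigma(c_k,\dot S_i)\big)$. If $d_i(c_k)$ is not defined or $e\big(d_i(c_k)\big)>\xi$, then $\rho_k$ and $\rho$ differ at $\xi$. If $e\big(d_i(c_k)\big)<\xi$, then they differ at $e\big(d_i(c_k)\big)$. So the conclusion of (2) can fail for $c_k$ only if $e\big(d_i(c_k)\big)=\xi$, and this happens for at most one $k$. As there are $N$ instances, one of our $N+1$ conditions satisfies (2) for all of them. We call it $c$, and strengthen it in $M(a)$ to get (1).

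\medskip

For (3), we start with $p'_j:=p_j$ and treat the instances in turn. Let $\rho:=e\big(\sigma(c,\dot S)\big)$ and $\rho':=e'\big(\sigma(p'_j,\dot T^\mu)\big)$. The length of $\rho$ is less than $\omega_1$ since $\dot S$ is new. If $\rho$ is shorter than $\rho'$, then we strengthen $c$ so that the next value of its stem is opposite to the corresponding value of $\rho'$. If $\rho'$ is shorter than $\rho$, then we strengthen $p'_j$ similarly. If the lengths are equal, then we strengthen both conditions, giving the next value $0$ to the first stem and $1$ to the second one. In each case, we only ask that a condition decide its own first undecided point in a prescribed way. So the extensions can be found in $M(a)$ and $M(a_j)$ respectively.\eop

\head{Notation.} If $x\in\W$, then $\delta_x:=\iota_{|x|+1}$ and $\PP_x:=\T_{\delta_x}$. If $x\in\I$, then $\delta_x:=\iota_{|x|}$ and $\PP_x:=\St_{\delta_x}$.

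\begin{thm}\label{gen} Let $(D_\delta)$, $(D'_\delta)$ be $z$-definable sequences of dense open subsets of $\St_\delta$, $\T_\delta$ respectively, indexed by the infinite countable limit ordinals. Then there are filters $G_x\subseteq\PP_x$, generic over $L[z]$, such that

(a) the map $g:\K\to\Tr$ defined by $g(x):=b_{G_x}$ is continuous,

(b) there are a condition $c^*$ and a term $p^*$ such that $c^*\in G_x\cap D_{\delta_x}$ for each $x\in\I$, and $p^*(\iota_{|x|},\iota_{|x|+1})\in G_x\cap D'_{\delta_x}$ for each $x\in\W$,

(c) if $x\neq y$, then each subset of $\min(\delta_x,\delta_y)$ in $L[z][G_x]\cap L[z][G_y]$ is in $L[z]$.\end{thm}

\noindent{\bf Proof.} We identify $\K$ with $2^\omega$, using an injective enumeration $(q_n)$ of $\Q$. If $s\in2^{<\omega}$, then $a_s:=\{q_k\mid s(k)=1\}\cup\{\lambda,\kappa\}$. We will define states $(a_s,p_s)$.

We first describe how to lift a condition. Let $s\in2^n$, $(a_s,p)$ be a state, $\nu$ be the least element of $a_s$ above $q_n$, and $c\leq\pi_\nu(p)$ be in $\St_\nu\cap M(a_s)$. By (I2), the tags of $c$ other than $\infty$ are below $q_n$. Each tag of $p$ is either such a tag, or at least $\nu>q_n+\omega$. Let $h\in\omega$ bound the lengths of the nodes of $c$. We extend $p$ to the domain of $c$. A new node $u$ of length $k$ gets the tag $q_n+(h-k)$ if $c(u)=\infty$, and the tag $c(u)$ otherwise (the sums here are ordinal sums in $M(a_{s1})$). This defines a condition $p'\leq p$ of $\T_\kappa$ in $M(a_{s1})$ with $\pi_{q_n}(p')=c$. We call it the {\bf lift} of $c$.

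\medskip

To begin the construction, we pick $c^*\in D_\lambda$ in $M(\{\lambda\})$. By (I2), $c^*\in M(\emptyset)$, so that all the realizations send it to the same condition, still denoted by $c^*$. We replace its tags $\infty$, except at the root, with tags of the form $\lambda+(h-k)$ as above. We then extend the result to a condition $p_\emptyset=p^*(\lambda,\kappa)\in D'_\kappa$.

We now treat the finite binary sequences one at a time, by increasing length. At each moment, the {\bf frontier} is the finite set of sequences $s$ for which $p_s$ is defined and which have not been treated yet. It contains exactly one initial segment of each $x$.

Let $s\in2^n$ be on the frontier, and $\nu\in a_s$. A {\bf move} at $(s,\nu)$ consists in applying Lemma \ref{move} to $n$, $(a_s,p_s)$, the other states on the frontier, and $\nu$. The conditions of these other states are replaced with the stronger conditions given by the lemma, and $c$ is the {\bf result} of the move. We treat $s$ as follows.

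\smallskip

- We make a move at $(s,\kappa)$, and replace $p_s$ with its result.

- We then make a move at $(s,\nu)$, where $\nu$ is the least element of $a_s$ above $q_n$. We let $p_{s1}$ be the lift of its result, and $p_{s0}:=p_s$.

\medskip

Fix $x\in\K$. If $x\in\W$, then we set $x^-:=x\cup\{\lambda\}$. If $x\in\I$, then $x^-$ is the largest well-ordered initial segment of $x$. In both cases, the increasing enumeration of the indiscernibles gives a bijection $e_x$ from $x^-$ onto the set of indiscernibles below $\delta_x$.

If $s$ is an initial segment of $x$, then the {\bf cut point} of $s$ (for $x$) is the least element $\nu$ of $a_s\setminus x^-$. A realization $e$ of $a_s$ is {\bf correct} (for $x$) if it agrees with $e_x$ on $a_s\cap x^-$ and $e(\nu)=\delta_x$. Correct realizations exist, and they send $\PP^\nu$ to $\PP_x$.

If $(a_s,p)$ is a state, then we set $p^x:=e\big(\pi_\nu(p)\big)\in\PP_x$. By (I2), $p^x$ does not depend on the correct realization $e$, and does not change if $s$ is replaced with a longer initial segment of $x$. So the conditions $p^x$, where $p$ ranges over the conditions successively attached to the initial segments of $x$, form a decreasing sequence. Let $G_x$ be the filter that they generate. Then (b) holds.

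\medskip

We say that a move at $(s,\nu)$, with $s\in2^n$ an initial segment of $x$, is {\bf true} for $x$ in the two following cases:

\smallskip

- $x\in\W$ and $\nu=\kappa$,

- $x\in\I$, $\nu\neq\kappa$, $q_n\in x$, and $q_n$ is the cut point of $s1$.

\smallskip

\noindent Infinitely many moves are true for $x$. When $x\in\I$, this is because $x\setminus x^-$ is nonempty and has no least element. In a true move, $\nu$ is the cut point of $s$, and the result $c$ satisfies $e(c)\in G_x$ for each correct $e$. Note also that the cut point of the initial segment of $x$ on the frontier changes only at true moves.

By (I3), each dense open subset of $\PP_x$ in $L[z]$ is of the form $t(e_x[d],\delta_x)$ with $d\subseteq x^-$ finite. In each sufficiently late true move, it is therefore the image of an element of $N_n(a_s,\nu)$ under the correct realizations. By Lemma \ref{move}.(1), $G_x$ is generic over $L[z]$.

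Let $u\in\omega^{<\omega}$. The set of conditions of $\T_\kappa$ defined at $u$ is dense open, and is the value of a term at $\kappa$. By the moves at $\kappa$, there is $n$ such that $p_s(u)$ is defined for each $s\in2^n$. The maps $p\mapsto p^x$ preserve zero and nonzero tags. So $x\vert n$ decides whether $u\in g(x)$, and (a) holds.

\medskip

It remains to prove (c). Assume that $x\neq y$ and that $S\subseteq\min(\delta_x,\delta_y)$ belongs to both extensions but not to $L[z]$. Then $S$ is the value at $G_x$ of a nice $\PP_x$-name $\dot S_x$. We may assume that $\dot S_x$ is new, by mixing it with a name for a real coding the generic tree. By (I3), $\dot S_x=t(e_x[d],\delta_x)$ for some pair $(t,d)$ with $d\subseteq x^-$. Similarly, $S$ is the value at $G_y$ of a new name $\dot S_y=t'(e_y[d'],\delta_y)$. We only consider moments late enough that the initial segments of $x$ and $y$ on the frontier are distinct, and that $(t,d)$ and $(t',d')$ contribute to the corresponding sets $N_n$.

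Consider a move which is true for $x$, and let $\bar c\in G_x$ be the image of its result under a correct realization. Let $(a',p')$ be the state of $y$ on the frontier just after this move, $\mu$ be its cut point, and $\dot T:=t'(d',\mu)$. By Lemma \ref{move}.(3),
\begin{equation}\label{block}
\sigma(\bar c,\dot S_x)\perp e'\big(\sigma(p',\dot T^\mu)\big)\mbox{ for each realization }e'\mbox{ of }a'.
\end{equation}
Consider now the first later move which is true for $y$. Just before it, let $(a'',p'')$ be the state of $y$ on the frontier, and $p$ be the condition of $x$ on the frontier. The cut point for $y$ is still $\mu$, so this move is made at $\mu$. Moreover, $p''\leq p'$ and $p^x\leq\bar c$. Let $e''$ be a realization of $a''$ correct for $y$. By (\ref{block}), applied to the restriction of $e''$ to $a'$,
$$\sigma(p^x,\dot S_x)\perp e''\big(\sigma(p'',\dot T^\mu)\big).$$
This is the hypothesis of Lemma \ref{move}.(2) for this second move, for the instance given by the state of $x$, its current cut point, our two names, and correct realizations. So the result $c''$ of this move satisfies
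$$\sigma(p^x,\dot S_x)\perp\sigma\big(e''(c''),\dot S_y\big).$$
As $p^x\in G_x$ and $e''(c'')\in G_y$, both stems are initial segments of the characteristic function of $S$. This is a contradiction.\eop

\section{Canonization}

\subsection{Preliminary results}

We collect the known consequences of determinacy that we need. An {\bf $\infty$-Borel code} is a description of a set of reals from the basic open sets by complements and well-ordered unions. Membership in the coded set is absolute to the inner models containing the code and the point.

\begin{thm}\label{facts} The following hold in $\LR$.

(a) Wadge's lemma holds, each set of reals has the Baire property, a well-ordered union of meager sets is meager, and each well-orderable set of reals is countable.

(b) (Solovay) Each real has a sharp, and each subset of $\omega_1$ is in $L[z]$ for some real $z$.

(c) (Woodin) Let $Z$ be a set of reals which is ordinal definable from a real $r$. Then $Z$ has an $\infty$-Borel code which is ordinal definable from $r$. If $Z$ is countable, then its elements are ordinal definable from $r$.

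(d) (Woodin) If $E$ is an equivalence relation on a Polish space $X$, then $(2^\omega,=)\sqsubseteq_cE$ or $X/E$ is well-orderable.

(e) (Hjorth) If $E$ is an equivalence relation on a Polish space $X$, then $\E_0\leq_cE$ or there is a function $\theta$ on $X$, whose values are sets of ordinals, such that $x\,E\,y\Leftrightarrow\theta(x)=\theta(y)$.\end{thm}

See [Kan] and [K] for (a) and (b), and [C-K] and [Hj] for (c)-(e). The statements (d) and (e) pass from the Baire space to $X$ by means of a continuous surjection.

\begin{lem}\label{wadge} Let $R\in\LR$ be a non-Borel relation on a Polish space $X$. Then there are continuous maps $f_0,f_1:\Tr\to X$ such that $\{b\in\Tr\mid f_0(b)\,R\,f_1(b)\}$ is either the set of well-founded trees, or its complement.\end{lem}

\noindent{\bf Proof.} Let $\pi:\omega^\omega\to X^2$ be a continuous surjection. By Suslin's theorem, $\pi^{-1}(R)$ and its complement are not both analytic. By Wadge's lemma, the set of well-founded trees is a continuous pre-image of one of them.\eop

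Let $\theta$ be a function on $\Tr$ whose values are sets of ordinals. We say that a set of ordinals $A$ {\bf computes} $\theta$ if there is a sequence $(C_\xi)_{\xi<\gamma}\in L[A]$ of $\infty$-Borel codes such that $\theta(b)$ is the set of $\xi<\gamma$ for which $b$ is in the set coded by $C_\xi$. In this case, $\theta(b)$ belongs to $L[A,b]$ and is defined there uniformly in $b$. We use this definition to interpret $\theta$ in the forcing language over $L[A]$.

Any finite family of such functions in $\LR$ is computed by some $A\in\LR$. Indeed, these functions are ordinal definable in $\LR$ from a single real $r$. By Theorem \ref{facts}.(c), we can choose for each set $\{b\mid\xi\in\theta(b)\}$ the least code which is ordinal definable from $r$, and code the resulting sequences by a set of ordinals.

\subsection{Proof of Theorem \ref{inter}}

Theorem \ref{inter} is the case $m=0$ of the following result.

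\begin{thm}\label{can} Let $A\in\LR$ be a set of ordinals computing $\theta_1,\dots,\theta_m$. Then there is $g:\K\to\Tr$ injective continuous with the following properties.

(a) The tree $g(x)$ is well-founded exactly when $x\in\W$.

(b) If $x\neq y$, then $L[A,g(x)]\cap L[A,g(y)]=L[A]$.

(c) On each side, each function $\theta_j\circ g$ has one of the three following types:

\quad type $c$: it is constant, with value in $L[A]$,

\quad type $l$: its values are in $L[A]$, and $\theta_j\big(g(x)\big)=\theta_j\big(g(y)\big)\Leftrightarrow|x|=|y|$,

\quad type $i$: it takes no value in $L[A]$.

(d) If $\theta_j\circ g$ has type $l$ on $\W$ and type $c$ on $\I$, then its value on $\I$ is not taken on $\W$.\end{thm}

By (b), if $\theta_j\circ g$ has type $i$ on the side of $x$, then $\theta_j\big(g(x)\big)\neq\theta_k\big(g(y)\big)$ for each $k$ and each $y\neq x$.

\medskip

\noindent{\bf Proof.} We consider the triples $(\PP,p,j)$, where $\PP$ is $\St_\delta$ or $\T_\delta$ for some countable $\delta$, $p\in\PP$, and $1\leq j\leq m$. We force over $L[A]$, and $\dot b$ is the name of the generic tree. A triple is {\bf free} if $p$ forces that $\theta_j(\dot b)$ is not in the ground model. It has {\bf value} $v\in L[A]$ if $p$ forces that $\theta_j(\dot b)=v$. The set of $p\in\PP$ such that, for each $j$, the triple $(\PP,p,j)$ is free or has a value is dense open. We call it $D_\delta$ if $\PP=\St_\delta$, and $D'_\delta$ if $\PP=\T_\delta$.

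By Theorem \ref{facts}.(a), $\omega_1$ is inaccessible in $L[A]$. So a single subset $Y\in L[A]$ of $\omega_1$ codes the set $L[A]\cap V_{\omega_1}$, the set of free triples, and the set of pairs of triples having a common value. By Theorem \ref{facts}.(b), $Y$ is constructible from a real. It is then definable, in the corresponding model, from this real, finitely many countable ordinals and the $\aleph_n$'s. Adding to the real some codes for these ordinals, we get a real $z$ such that $Y$ is $z$-definable.

Theorem \ref{gen} now provides $(G_x)$, $g$, $c^*$ and $p^*$. As $L[A]\cap V_{\omega_1}\subseteq L[z]$, each $G_x$ is generic over $L[A]$. In particular, (a) holds and $g(x)\notin L[A]$. The injectivity of $g$ will therefore follow from (b).

\medskip

(b) Assume that $x\neq y$, $\delta_x\leq\delta_y$, and some $S\in L[A][G_x]\cap L[A][G_y]$ is not in $L[A]$. If $S$ has minimal rank, then $S\subseteq L[A]$. Using the canonical well-order of $L[A]$, we may thus assume that $S$ is a set of ordinals. Let $\dot S\in L[A]$ be a $\PP_x$-name for $S$. For each condition which does not decide $\dot S$ completely, consider the first ordinal whose membership in $\dot S$ it does not decide. These ordinals form a set $Z\in L[A]$, and there is an injection $k:Z\to\delta_x$ in $L[A]$.

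The set $S':=k[S\cap Z]$ is in $L[A][G_x]\cap L[A][G_y]$. Its nice names are in $L[A]\cap V_{\omega_1}$, so that $S'\in L[z][G_x]\cap L[z][G_y]$. By Theorem \ref{gen}.(c), $S'\in L[z]$. As $G_x$ is generic over $L[z]$, some $p\in G_x$ completely decides the nice name for $S'$ derived from $\dot S$. So $p$ decides ``$\xi\in\dot S$'' for each $\xi\in Z$. By the definition of $Z$, $p$ decides $\dot S$ completely. Hence $S\in L[A]$, a contradiction.

\medskip

(c) Fix $j$. Below, $\alpha<\beta<\gamma<\delta$ range over the countable indiscernibles of $L[z]$. By indiscernibility, either all the triples $(\St_\alpha,c^*,j)$ are free, or each of them has a value $v(\alpha)$. In the first case, $\theta_j\circ g$ has type $i$ on $\I$. In the second case, $\theta_j\big(g(x)\big)=v(\iota_{|x|})$ for $x\in\I$. The equality $v(\alpha)=v(\beta)$ can be read from $Y$, so it holds either always or never. This gives type $c$ or type $l$.

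Similarly, either $\theta_j\circ g$ has type $i$ on $\W$, or each triple $\big(\T_\beta,p^*(\alpha,\beta),j\big)$ has a value $w(\alpha,\beta)$. In the second case, $\theta_j\big(g(x)\big)=w(\iota_{|x|},\iota_{|x|+1})$ for $x\in\W$. Assume that the type is not $l$. By indiscernibility, one of the equalities $w(\alpha,\beta)=w(\beta,\gamma)$, $w(\alpha,\beta)=w(\gamma,\delta)$ holds identically. The first one implies the second one, and the second one implies that $w$ is constant. So the type is $c$.

\medskip

(d) Here $v$ is constant. If its value is $w(\alpha,\beta)$ for some $\alpha<\beta$, then $w(\alpha,\beta)=v(\gamma)$ holds for some, and thus for all, $\alpha<\beta<\gamma$. So $w$ is constant, which is not the case.\eop

We identify a point of a Polish space with the set of indices of its neighbourhoods in a fixed countable basis. So Theorem \ref{can} applies to maps into Polish spaces, and to truth values. A function with two possible values must have type $c$ on each side.

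\begin{cor}\label{cont} In Theorem \ref{can}, assume that the list of the $\theta_j$'s includes two continuous maps $f_0,f_1:\Tr\to X$, with $X$ Polish, and the truth value of $f_0(b)=f_1(b)$. Let $h_\varepsilon:=f_\varepsilon\circ g$.

(a) Either $h_\varepsilon$ is constant, or it has type $i$ on both sides and is injective.

(b) Either $h_0=h_1$, or $h_0(x)\neq h_1(x)$ for each $x$.\end{cor}

\noindent{\bf Proof.} (a) Type $l$ is impossible since $L[A]$ has countably many reals. If $h_\varepsilon$ is constant on a side, then it is constant, by density.

(b) The set where $h_0$ and $h_1$ agree is closed, and is a union of sides.\eop

\section{Equivalence relations}

\subsection{The antichain}

\begin{lem}\label{anti} The elements of $\mathcal{B}\setminus\{\E_0\}$ are not Borel, and $\mathcal{B}$ is a $\leq_B$-antichain.\end{lem}

\noindent{\bf Proof.} We argue in $\LR$, where $\omega_1$ does not inject into the reals. The relations $\E_{cc},\E_{lc},\E_{ic},\E_{ci}$ have a non-Borel class. The side $C$ is a continuous pre-image of $\E_3^C$. The projection of $\E_{li}$ minus the diagonal is $\W\setminus\{\emptyset\}$, which is not analytic. Finally, the quotient of $\F$ is well-orderable and uncountable, so $\F$ is not Borel by Silver's theorem.

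In particular, none of these eight relations is reducible to $\E_0$. Each of them has complete invariants which are subsets of $\omega_1$. By Theorem \ref{facts}.(a) and the topological zero-one law, an $\E_0$-invariant function with such values is constant on a comeager set. So $\E_0$ is not reducible to any of them.

The relations $\F,\E_{lc},\E_{ic},\E_3^\I$ are analytic, and $\E_{ci},\E_{li},\E_3^\W$ are co-analytic. So there is no reduction between these two groups. The relation $\E_{cc}$ is neither analytic nor co-analytic, and is the only element of $\mathcal{B}$ with finitely many classes. So it is incomparable with the others. Inside each group, we use three observations.

\smallskip

- The ordinal $\omega_1$ injects into the quotients of $\F,\E_{lc},\E_{li}$, while those of $\E_{ic},\E_{ci},\E_3^C$ inject into the reals. So none of the former is reducible to one of the latter.

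- The quotients of $\F,\E_{lc}$ are well-orderable, while those of $\E_{ic},\E_3^\I$ are not. So none of the latter is reducible to one of the former.

- The classes of $\F,\E_{li},\E_3^C$ are Borel. So none of $\E_{lc},\E_{ic},\E_{ci}$ is reducible to one of them.

\smallskip

Four possibilities remain: $\F\leq_B\E_{lc}$, $\E_3^\I\leq_B\E_{ic}$, $\E_3^\W\leq_B\E_{ci}$ and $\E_3^\W\leq_B\E_{li}$. Let $h$ be a Borel reduction. In the first three cases, the pre-image $Z$ of the non-Borel class of the target is empty or a class of the source, hence Borel. In the first case, $h$ sends the complement of $Z$ onto an analytic subset of $\W$. The order types are bounded on this set, so that $\E_{lc}$ is relatively Borel on it. In the next two cases, $h$ sends the complement of $Z$ into a set where the target is equality. So in these three cases the source is Borel, a contradiction.

In the last case, $N:=\{x\mid h(0,x)=h(1,x)\}$ is a Borel subset of $\W$. If $x\in\W\setminus N$, then $h(0,x)$ and $h(1,x)$ are distinct and equivalent, so $h(0,x)\in\W$. The map $x\mapsto|h(0,x)|$ is then injective on $\W\setminus N$, which is therefore countable. So $\W$ is Borel, a contradiction again.\eop

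\subsection{Proof of Theorems \ref{nine} and \ref{three}}

\begin{lem}\label{har} There is $H:2^\omega\to\I$ injective continuous such that $|H(r)|=\omega_1^r$.\end{lem}

\noindent{\bf Proof.} By [Har], there is a linear order on $\omega$, uniformly recursive in $r$, which is not a well-order and whose well-ordered part has type $\omega_1^r$ (see also Section 3 in [Ch]). We embed it into the negative rationals, sending $n$ to the first suitable rational of index at least $n$. The range of this embedding depends continuously on $r$. We let $H(r)$ be the union of this range and $\{n\in\omega\mid r(n)=1\}$.\eop

\noindent{\bf Proof of Theorem \ref{nine}.} By Lemma \ref{anti}, $\mathcal{B}$ is an antichain of non-smooth relations. So (a) and (b) are incompatible. Assume that $E$ is not smooth.

If $h$ is a continuous reduction of $\E_0$ to $E$, then the restriction of $E$ to the compact set $h[2^\omega]$ is $(h\times h)[\E_0]$. It is $K_\sigma$ and non-smooth, so that $\E_0\sqsubseteq_cE$ by [Ha-K-Lo]. We may therefore assume that $\E_0\not\leq_cE$. Then $E$ is not Borel, by [Ha-K-Lo] again, and Theorem \ref{facts}.(e) gives a complete invariant $\theta$.

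Let $f_0,f_1$ be given by Lemma \ref{wadge}. We apply Theorem \ref{can} to $\theta\circ f_0$, $\theta\circ f_1$ and the three functions in Corollary \ref{cont}, and set $h_\varepsilon:=f_\varepsilon\circ g$. There is a side $C$ such that
$$h_0(x)\ E\ h_1(x)\Leftrightarrow x\in C.$$
Let $E_\varepsilon:=(h_\varepsilon\times h_\varepsilon)^{-1}(E)$. By Corollary \ref{cont}, $h_\varepsilon$ is injective unless $E_\varepsilon$ has only one class.

\head{Case 1.} For some $\varepsilon$, $\theta\circ h_\varepsilon$ has type $l$ on $\I$.

Then $h_\varepsilon\circ H$ shows that $\F\sqsubseteq_cE$.

\head{Case 2.} Both functions $\theta\circ h_\varepsilon$ have type $c$ or $i$ on $\I$.

By Theorem \ref{can}, either $E_\varepsilon$ has only one class, or $E_\varepsilon=\E_{uv}$, where $u\in\{c,l,i\}$ and $v\in\{c,i\}$ are the types of $\theta\circ h_\varepsilon$ on $\W$ and $\I$. If the second alternative holds with $(u,v)\neq(i,i)$, then $\E_{uv}\in\mathcal{B}$ and $\E_{uv}\sqsubseteq_cE$. So we may assume that each $\theta\circ h_\varepsilon$ is constant, or of type $i$ on both sides.

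If $\theta\circ h_\varepsilon$ is constant, then $C$ is a class of $E_{1-\varepsilon}$, which is now impossible. Thus both functions have type $i$ on both sides. It follows that $h_\varepsilon(x)$ and $h_\eta(y)$ are inequivalent if $x\neq y$. So $(\varepsilon,x)\mapsto h_\varepsilon(x)$ reduces $\E_3^C$ to $E$. As $h_0\neq h_1$, this map is injective by Corollary \ref{cont}.(b).\eop

\noindent{\bf Proof of Theorem \ref{three}.} The three relations have uncountably many classes, so (a) and (b) are incompatible. The relations $\E_{lc}$ and $\F$ are not Borel, and have well-orderable quotients in $\LR$. So they are incomparable with equality. They are incomparable with each other by Lemma \ref{anti}.

Assume that $E$, defined on $X$, has uncountably many classes and is not above equality. By Theorem \ref{facts}.(d), $E$ has a complete invariant $\theta\in\LR$ whose range is an ordinal $\gamma\geq\omega_1$. Let $\pi:\omega^\omega\to X$ be a continuous surjection. We use a Solovay game. Player I builds $b\in\Tr$ bit by bit, and Player II builds $r\in\omega^\omega$. Player II wins if $b$ is ill-founded, or $\mbox{rank}(b)\leq\theta\big(\pi(r)\big)<\omega_1$.

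A winning strategy for Player I would produce an analytic set of well-founded trees. Their ranks would be bounded, and Player II could defeat the strategy. So Player II has a winning strategy. This gives $f:\Tr\to X$ continuous such that $\mbox{rank}(b)\leq\theta\big(f(b)\big)<\omega_1$ if $b$ is well-founded.

We apply Theorem \ref{can} to $\theta\circ f$ and the functions in Corollary \ref{cont}, with $f_0=f_1=f$, and set $h:=f\circ g$. The values of $\theta\circ h$ are ordinals, so type $i$ does not occur. As $\W$ is not Borel, the ranks of the trees $g(x)$, $x\in\W$, are unbounded in $\omega_1$. So $\theta\circ h$ has type $l$ on $\W$, and $h$ is injective. If $\theta\circ h$ has type $c$ on $\I$, then $h$ shows that $\E_{lc}\sqsubseteq_cE$. If it has type $l$ on $\I$, then $h\circ H$ shows that $\F\sqsubseteq_cE$.\eop

\section{Locally countable relations}

The examples in this section are modelled on those of Section 2.3 in [L2].

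\head{Notation.} If $C$ is a side, then $\Delta(C):=\{(x,x)\mid x\in C\}$ is viewed as a relation on $\K$. If $t:2\times2\to\{\emptyset,\W,\I,\K\}$, then
$$\mathbb{R}_t:=\big\{\big((\varepsilon,x),(\eta,x)\big)\in\D^2\mid x\in t(\varepsilon,\eta)\big\}.$$
Let $P$ be the set of those $t$ for which $t(0,0),t(1,1)\in\{\emptyset,\K\}$ and at least one of $t(0,1),t(1,0)$ is a side. It has $4\cdot12=48$ elements. Exchanging $0$ and $1$ acts on $P$, preserves the isomorphism type of $\mathbb{R}_t$, and has $4$ fixed points. So there are $26$ orbits. The set $\mathcal{A}$ consists of $\Delta(\W)$, $\Delta(\I)$, and one relation $\mathbb{R}_t$ for each orbit. Its 28 elements are locally countable and not Borel.

\begin{lem}\label{antiloc} The set $\mathcal{A}$ is a $\sqsubseteq_c$-antichain.\end{lem}

\noindent{\bf Proof.} The relation $\Delta(\W)$ is co-analytic and $\Delta(\I)$ is analytic, so they are incomparable. If $t\in P$, then $\mathbb{R}_t$ relates some distinct points, so it does not embed into $\Delta(C)$. Its trace on the diagonal is Borel, so $\Delta(C)$ does not embed into it.

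Let $h$ embed $\mathbb{R}_t$ into $\mathbb{R}_{t'}$, with $t,t'\in P$. We may assume that $C:=t(0,1)$ is a side. The set of $x$ such that $h(0,x)$ and $h(1,x)$ have the same second coordinate is Borel and contains $C$. On this set, their first coordinates differ. So, exchanging $0$ and $1$ in $t'$ if necessary, we get a Borel set $Z$ and a continuous map $k:Z\to\K$ such that $C\cap Z$ is not Borel and $h(\varepsilon,x)=\big(\varepsilon,k(x)\big)$ for $x\in Z$. Then
$$t(\varepsilon,\eta)\cap Z=k^{-1}\big(t'(\varepsilon,\eta)\big).$$
The set $\W\cap Z$ is not analytic, and $\I\cap Z$ is not co-analytic. So $t'(0,1)=C$. It follows that $k^{-1}(B)=B\cap Z$ for each $B\in\{\emptyset,\W,\I,\K\}$. As these four traces are distinct, $t=t'$.\eop

\noindent{\bf Proof of Theorem \ref{loc}.} Let $R\in\LR$ be a non-Borel locally countable relation, and $f_0,f_1$ be given by Lemma \ref{wadge}. In $\LR$, fix a real $r$ from which these objects are ordinal definable. By Theorem \ref{facts}.(c), the elements of the vertical section of $R$ at $f_\varepsilon(b)$ are ordinal definable from $r$ and $b$. We list them in the corresponding canonical order, and code this list by a set of ordinals $\psi_\varepsilon(b)$.

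We apply Theorem \ref{can} to $\psi_0,\psi_1$, the three functions in Corollary \ref{cont}, and the truth values of the four statements $f_\varepsilon(b)\,R\,f_\eta(b)$. Let $h_\varepsilon:=f_\varepsilon\circ g$, and
$$t(\varepsilon,\eta):=\{x\in\K\mid h_\varepsilon(x)\,R\,h_\eta(x)\}.$$
Each of these sets is a union of sides, and $C:=t(0,1)$ is a side. If one of the $h_\varepsilon$'s were constant, then $C$ would be a continuous pre-image of a countable set. So both maps are injective and take no value in $L[A]$.

Let $x\neq y$. If $h_\varepsilon(x)=h_\eta(y)$ or $h_\varepsilon(x)\,R\,h_\eta(y)$, then $h_\eta(y)\in L[A,g(x)]$, since $A$ computes $f_\varepsilon$ and $\psi_\varepsilon$. As $h_\eta(y)$ is also in $L[A,g(y)]$, it is in $L[A]$, a contradiction. So $h_\varepsilon(x)$ and $h_\eta(y)$ are distinct and unrelated.

If some $t(\varepsilon,\varepsilon)$ is a side, then $h_\varepsilon$ embeds $\Delta\big(t(\varepsilon,\varepsilon)\big)$ into $R$. Otherwise $t\in P$, and $h_0\neq h_1$ since $t(0,0)\neq t(0,1)$. By Corollary \ref{cont}.(b), the map $(\varepsilon,x)\mapsto h_\varepsilon(x)$ then embeds $\mathbb{R}_t$ into $R$. Together with Lemma \ref{antiloc}, this shows that $\mathcal{A}$ is an antichain basis.

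Finally, a relation reducible to a graph is a graph, and similarly for equivalence relations. The equivalence relations in $\mathcal{A}$ are $\E_3^\W$ and $\E_3^\I$. The graphs in $\mathcal{A}$ are obtained from these two relations by removing the diagonal.\eop

\section{References}

\noindent[Bu]\ \ J. P. Burgess, Equivalences generated by families of Borel sets, {\it Proc. Amer. Math. Soc.} 69 (1978), 323-326

\noindent[C-K]\ \ A. E. Caicedo and R. Ketchersid, A trichotomy theorem in natural models of AD$^+$, {\it Set theory and its applications, Contemp. Math.} 533 (2011), 227-258

\noindent[Ch]\ \ W. Chan, The countable admissible ordinal equivalence relation, {\it Ann. Pure Appl. Logic} 168 (2017), 1224-1246

\noindent[Ha]\ \ L. Harrington, Analytic determinacy and $0^\sharp$, {\it J. Symbolic Logic} 43 (1978), 685-693

\noindent[Ha-K-Lo]\ \ L. Harrington, A. S. Kechris and A. Louveau, A Glimm-Effros dichotomy for Borel equivalence relations, {\it J. Amer. Math. Soc.} 3 (1990), 903-928

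\noindent[Ha-S]\ \ L. Harrington and R. L. Sami, Equivalence relations, projective and beyond, {\it Logic Colloquium '78}, North-Holland, 1979, 247-264

\noindent[Har]\ \ J. Harrison, Recursive pseudo-well-orderings, {\it Trans. Amer. Math. Soc.} 131 (1968), 526-543

\noindent[Hj]\ \ G. Hjorth, A dichotomy for the definable universe, {\it J. Symbolic Logic} 60 (1995), 1199-1207

\noindent[Hj-K]\ \ G. Hjorth and A. S. Kechris, Analytic equivalence relations and Ulm-type classifications, {\it J. Symbolic Logic} 60 (1995), 1273-1300

\noindent[Kan]\ \ A. Kanamori, {\it The Higher Infinite}, second edition, Springer-Verlag, 2003

\noindent[K]\ \ A. S. Kechris, {\it Classical Descriptive Set Theory}, Springer-Verlag, 1995

\noindent[La-Z]\ \ P. B. Larson and J. Zapletal, {\it Geometric Set Theory}, Amer. Math. Soc., 2020

\noindent[L1]\ \ D. Lecomte, On the complexity of Borel equivalence relations with some countability property, {\it Trans. Amer. Math. Soc.} 373 (2020), 1845-1883

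\noindent[L2]\ \ D. Lecomte, On small analytic relations, arXiv:2005.13212

\noindent[Si]\ \ J. H. Silver, Counting the number of equivalence classes of Borel and coanalytic equivalence relations, {\it Ann. Math. Logic} 18 (1980), 1-28

\noindent[So]\ \ R. M. Solovay, A model of set-theory in which every set of reals is Lebesgue measurable, {\it Ann. of Math.} 92 (1970), 1-56

\noindent[Sp]\ \ O. Spinas, Ramsey and freeness properties of Polish planes, {\it Proc. London Math. Soc.} 82 (2001), 31-63

\noindent[St]\ \ J. R. Steel, Forcing with tagged trees, {\it Ann. Math. Logic} 15 (1978), 55-74

\noindent[Z]\ \ J. Zapletal, {\it Forcing Borel reducibility invariants}, manuscript, 2013

\end{document}
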